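\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\E}{\mathscr{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bN}{\mathbf{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Minimal energy excludes minimal discrepancy]{Minimal energy points on the sphere\\ do not have minimal discrepancy}
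\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $N$ points on $\Sp$ whose logarithmic energy is within $O(\sqrt N)$ of the minimum have spherical cap discrepancy at least $cN^{-3/4}\log N$. This exceeds Beck's upper bound for the least possible discrepancy by an unbounded factor. Hence neither the elliptic Fekete points nor any solution of Smale's 7th problem has discrepancy of optimal order. The same holds for the minimizers of all Riesz energies with $s>0$, and for the logarithmic energy on $\RP$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Small logarithmic energy and small spherical cap discrepancy are two standard ways of saying that a finite subset of $\Sp$ is well distributed. Constructions are commonly judged by both, as Beltr\'an, Etayo and L\'opez-G\'omez \cite{BEL} do for the generalized Diamond ensemble, and one would like a single family that is optimal for the two. We show that there is no such family.

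\subsection{Logarithmic and Riesz energies}
For $\omega_N=\{x_1,\dots,x_N\}\subset\Sp$ put
\[
\E_0(\omega_N)=\sum_{i\ne j}\log\frac1{|x_i-x_j|},\qquad
\E_s(\omega_N)=\sum_{i\ne j}\frac1{|x_i-x_j|^s}\quad(s>0).
\]
Let $m_{s,N}$ be the minimum of $\E_s$, and $m_N=m_{0,N}$. The minimizers of $\E_0$ are the elliptic Fekete points, and $s=1$ is Thomson's problem. Smale's 7th problem \cite{Sm} asks for an efficient construction of sets with $\E_0(\omega_N)-m_N\le c\log N$.

\subsection{The minimal energy}
B\'etermin and Sandier \cite{BS} proved that
\[
m_N=(\tfrac12-\log2)N^2-\tfrac12N\log N+C_{\log}N+o(N).
\]
The value of $C_{\log}$ predicted in \cite{BHS} follows from the recent proof that the triangular lattice is universally optimal. We use that result in the following form. Throughout, $\Lambda\subset\R^2$ is the triangular lattice of covolume $1$, and $\widehat f(k)=\int f(x)e^{-ik\cdot x}dx$.

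\begin{theorem}[\cite{OAI}]\label{thm:LP}
For every $\alpha>0$ there is a real radial Schwartz function $f$ on $\R^2$ with $f(x)\le e^{-\alpha|x|^2}$, $\widehat f\ge0$ and $\widehat f(0)-f(0)=\sum_{v\in\Lambda\setminus0}e^{-\alpha|v|^2}$.
\end{theorem}

\subsection{Spherical cap discrepancy}
The discrepancy of $\omega_N$ is
\[
D(\omega_N)=\sup_{C}\left|\frac{\#(\omega_N\cap C)}N-\frac{\operatorname{area}(C)}{4\pi}\right|,
\]
where $C$ runs over the spherical caps. Beck \cite{Be1,Be2} proved that
\begin{equation}\label{eq:beck}
cN^{-3/4}\le\min_{\omega_N}D(\omega_N)\le c'N^{-3/4}\sqrt{\log N}.
\end{equation}
For the $L^2$ version of the discrepancy, the optimal order $N^{-3/4}$ is attained by explicit Diamond points \cite{BMO}.

\subsection{The discrepancy of minimal energy points}
Earlier work gives upper bounds. For elliptic Fekete points, Brauchart \cite{Br} obtained $O(N^{-1/4})$ and Wolff obtained $O(N^{-1/3})$; see Marzo and Mas \cite{MM}, who extend Wolff's method to Riesz energies. For $s=1$, G\"otz \cite{Go} obtained $O(N^{-1/2}\log N)$, which is Korevaar's conjecture up to the logarithm. The survey \cite{BG} remarks in this connection that minimal Coulomb energy points do not have low discrepancy. However, we have not found in the literature a proof, with caps as test sets, of any lower bound beyond \eqref{eq:beck}.

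\subsection{Main results and a conjecture}

\begin{theorem}\label{thm:main}
For each $s\ge0$ there are $c>0$ and $N_0$ with the following property. If $N\ge N_0$, $1\le M\le\log N$ and $\E_s(\omega_N)\le m_{s,N}+MN^{(1+s)/2}$, then
\[
D(\omega_N)\ge \frac{c}{\sqrt M}\,N^{-3/4}\log N .
\]
\end{theorem}

Comparison with \eqref{eq:beck} gives the following at once.

\begin{corollary}
The discrepancy of elliptic Fekete points, of solutions of Smale's 7th problem, and of minimizers of $\E_s$ is at least $c\sqrt{\log N}$ times the least possible one. Conversely, every family with $D(\omega_N)=O(N^{-3/4}\sqrt{\log N})$ satisfies $\E_0(\omega_N)-m_N\ge c\sqrt N\log N$ for large $N$.
\end{corollary}

The logarithmic energy of $\omega_N\subset\RP$ equals $\frac12\E_0(\omega_N\cup-\omega_N)+N^2\log2$; see \cite{BEL}. The first assertion below confirms the conjecture on antipodal sets stated in that paper.

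\begin{corollary}\label{cor:proj}
For even $N$, the least value of $\E_0$ on antipodal sets is $m_N+O(\sqrt N)$. The minimizers of the logarithmic energy on $\RP$ have discrepancy at least $cN^{-3/4}\log N$ with respect to balls.
\end{corollary}

These results leave open Smale's problem and the gap in \eqref{eq:beck}. We also do not expect them to give the true order for exact minimizers.

\begin{conjecture}
There is $c>0$ such that elliptic Fekete points satisfy $D(\omega_N)\ge N^{-3/4+c}$ for large $N$.
\end{conjecture}

\subsection{Structure of the paper}
In Section~\ref{sec:energy} we show that a set of nearly minimal energy is a triangular crystal with $O(\sqrt N)$ defects. The local analysis follows Theil \cite{Th}; a related bound on non-hexagonal Voronoi cells appears in \cite[App.~B]{Abr}. Our comparison configuration joins lattice patches by the dislocation walls of Read and Shockley \cite{RS}, in the spirit of the grain boundaries predicted in \cite{BNT}. (A different construction, with excess energy $N^{2/3}$ under a locality assumption, is in \cite{Ka}.)

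In Section~\ref{sec:orient} we find a region where the crystal turns more slowly than the sphere curves, by a factor $\log N$. This is an estimate of Read--Shockley type; see \cite{LL,Gi,FGS} for related ones in continuum models.

In Section~\ref{sec:focus} we show that the geodesics normal to the rows of such a crystal must focus, and that caps detect this. The averaging used there is that of C\'ordoba's Kakeya estimate \cite{Co}, read as a lower bound. Section~\ref{sec:aux} contains two lemmas on spherical harmonics.

\section{Energy and crystalline order}\label{sec:energy}

From now on $N$ is large and $\omega$ is a set of $N$ points on the sphere $S$ of radius $T$ and area $4\pi T^2=N$. We put $\mu=\sum_{x\in\omega}\delta_x$ and $\nu=\mu-dx$. We write $\mu_j$ for the component of $\mu$ of degree $j$ in spherical harmonics, and $k_j=(j+\frac12)/T$. The minimal distance of $\Lambda$ is $a=(4/3)^{1/4}$. The symbols $\lesssim$ and $O(\cdot)$ hide constants independent of $N$, $M$ and $\omega$.

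\subsection{The defect of a configuration}

\begin{definition}
Two points of $\omega$ form a \emph{close pair} if $|x-y|<0.99a$, and a \emph{bond} if $0.99a\le|x-y|\le1.01a$. For a bond $e$ put $\varepsilon_e=|x-y|-a$. A point is \emph{regular} if it has exactly six bonds and neither it nor its six neighbours belongs to a close pair. Let
\[
\cD=\#\{\text{irregular points}\}+\#\{\text{close pairs}\}+\sum_e\varepsilon_e^2,
\]
and let $\cA$ be the area of the \emph{void} $\{x\in S:\dist(x,\omega)>2\}$. The \emph{defect} of $\omega$ is $\cF=\cD+\cA$. For a disc $B$, we write $\cF(B)$ for the contribution of the points, pairs and void in $B$.
\end{definition}

Divide $S$ into cells of diameter less than $1$, with $O(r^2)$ cells meeting any disc of radius $r\ge1$. If the cells contain $n_1,n_2,\dots$ points, then
\begin{equation}\label{eq:cells}
\sum_i n_i(n_i-1)\le2\cD.
\end{equation}

Consecutive bonds at a regular point make angles between $58^\circ$ and $67^\circ$. So there is no further point within $1.5a$ of it, since such a point would form a close pair with a neighbour. In particular, consecutive neighbours are bonded if one of them is regular.

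Now let $B$ be a disc of radius between $20$ and $T^{3/4}$ which meets $\omega$, and suppose that $2B$ contains no irregular point. By the above, $B$ is covered by non-overlapping triangles of bonds, six around each vertex. Project onto a tangent plane at a point within distance $R\le T^{3/4}$ of all of $B$. Since $B$ is simply connected, there is an orientation preserving piecewise affine map $\Phi\colon B\to\R^2$ which takes these triangles to those of $\Lambda$. We call it a \emph{lattice chart}. It is unique up to a symmetry of $\Lambda$, it satisfies $\Phi^{-1}(\Lambda)=\omega\cap B$, and on each triangle
\begin{equation}\label{eq:chart}
\dist(\nabla\Phi,SO(2))\lesssim\max_e|\varepsilon_e|+R^2/T^2 .
\end{equation}

\subsection{Short range interactions}
For a function $K$ on $[0,\infty)$ which is $C^2$ on $[\frac12,\infty)$, put
\begin{gather*}
X(K)=\sum_{x\ne y\in\omega}K(|x-y|)-N\sum_{v\in\Lambda\setminus0}K(|v|),\\
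\|K\|=\sup_{r\ge0}(1+r)^p|K|+\sup_{r\ge1/2}(1+r)^p(|K'|+|K''|),
\end{gather*}
where $p$ is a large absolute constant. Let $V=\sum_e\varepsilon_e$.

\begin{lemma}\label{lem:CB}
We have $aV=-\sqrt3\,\cA+O(\cD+1)$ and $|X(K)|\le C_*\|K\|(\cF+1)$, where $C_*$ is absolute.
\end{lemma}

\begin{proof}
Here $C$ denotes absolute exponents, and $C_0$ is a large absolute constant. Let $20\le r\le T^{1/C_0}$. Call $x\in\omega$ \emph{flat} if $B(x,10r)$ contains no irregular point and $\sum\varepsilon_e^2\le r^{-C_0}$ there. The points which are not flat lie in $O(r^C\cD)$ cells. By \eqref{eq:cells}, only $O(r^C\cD)$ points, and $O(r^C\cD)$ pairs at distance at most $r$, lie within $O(r)$ of them.

First take $r=20$ and consider the triangles with a flat vertex. Each has area
\[
\tfrac12+\tfrac a{2\sqrt3}\textstyle\sum\varepsilon_e+O(\sum\varepsilon_e^2+T^{-2}),
\]
with sums over its sides. So together they cover an area $N+aV/\sqrt3+O(\cD+1)$. The uncovered area is $\cA+O(\cD)$, which proves the first claim.

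For the second claim, a dyadic partition of unity reduces us to proving $|X(K)|\lesssim r^C(\cF+1)$ when $K$ is supported in $[0,r]$, $|K|\le1$, and $|K'|,|K''|\le1$ on $[\frac12,\infty)$. If $r>T^{1/C_0}$ this follows from \eqref{eq:cells}.

Otherwise let $x$ be flat and take a lattice chart with $\Phi_x(x)=0$. It is uniformly close to an isometry on $B(x,5r)$. For $v\in\Lambda\setminus0$ with $|v|\le2r$, fix a chain of $O(r)$ triangles of $\Lambda$ from $0$ to $v$. Up to $O(r^CT^{-2})$, the distance $|x-\Phi_x^{-1}(v)|$ is a smooth function of the bond lengths in the chain, with first and second derivatives $O(r^C)$. Taylor's formula gives
\[
\sum_{y\ne x}K(|x-y|)=\sum_{v\ne0}K(|v|)+\sum_eg(\Phi_xe)\,\varepsilon_e+O\Big(r^C\sum_{e\subset B(x,10r)}\varepsilon_e^2+r^CT^{-2}\Big).
\]
Here $g=O(r^C)$ is a function on the edges of $\Lambda$, independent of $x$ and supported within $3r$ of the origin. By averaging over the six choices of $\Phi_x$ we may assume that $g$ is invariant under rotation by $\pi/3$.

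Now sum over the flat points. Every bond with only flat points within $4r$ receives the same coefficient $\frac13\sum g$. Hence $|X(K)|\lesssim r^C(|V|+\cD+1)$, and the first claim finishes the proof.
\end{proof}

\begin{lemma}\label{lem:detect}
There is a bounded function $\phi$, compactly supported in $(0,\infty)$, such that $G_\phi(r)=\int e^{-\alpha r^2}\phi(\alpha)\,d\alpha$ satisfies $X(G_\phi)\ge\cF-O(1)$.
\end{lemma}

\begin{proof}
Choose a smooth $K_0$ which equals a large constant $A$ on $[0,0.99a]$ and vanishes on $[1.01a,\infty)$, with $K_0(a)=-1$ and $K_0(a+\varepsilon)\ge-1+\varepsilon^2$ in between. If $\deg x$ is the number of bonds at $x$, then
\[
X(K_0)\ge2A\,\#\{\text{close pairs}\}+2\sum_e\varepsilon_e^2+\sum_x(6-\deg x).
\]
If neither $x$ nor a point bonded to it is in a close pair, then $\deg x\le6$, with equality only when $x$ is regular. The number of the other points and the sum of their degrees are $O(\#\{\text{close pairs}\})$, by counting in cells. Thus $X(K_0)\ge\cD$ for large $A$.

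Next choose a smooth $K_1$ supported in $[0.99a,1.01a]$ with $K_1(a+\varepsilon)=-\varepsilon$ for small $\varepsilon$. Then $X(K_1)=-2V+O(\cD)$. By Lemma~\ref{lem:CB}, some combination $K$ of $K_0$ and $K_1$ has $X(K)\ge2\cF-O(1)$.

In the variable $y=e^{-r^2}$ the function $K/y$ is smooth on $[0,1]$. Approximating it by polynomials in $C^2[0,1]$ approximates $K$ in the norm $\|\cdot\|$ by linear combinations of Gaussians, and hence by functions $G_\phi$. Take $\|K-G_\phi\|\le1/C_*$ and apply Lemma~\ref{lem:CB}.
\end{proof}

\subsection{The energy controls the defect}
Put $\cC=\sum_{j\ge1,\;k_j\le2}k_j^{-2}\|\mu_j\|_2^2$. Energies are now computed on $S$.

\begin{proposition}\label{prop:energy}
For each $s\ge0$ there are $c,C>0$ and numbers $E_N$ such that
\[
\E_s(\omega)-E_N\ge c\,\cF-CT
\]
for all $\omega$, and $\E_s(\omega)-E_N\le C(\cF+\cC+T)$ for all $\frac12$-separated $\omega$.
\end{proposition}

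\begin{proof}
Let $f$ be as in Theorem~\ref{thm:LP}. By Lemma~\ref{lem:mult} and $\|\mu_0\|_2^2=N$,
\[
\sum_{x,y}f(|x-y|)\ge N\widehat f(0)-O(T+\cF/T).
\]
Therefore, for each fixed $\alpha>0$,
\begin{equation}\label{eq:gauss}
X(e^{-\alpha r^2})\ge-C_\alpha(T+\cF/T).
\end{equation}

Let $0<\alpha_1<\alpha_2$. Up to a positive factor and an additive constant, the kernel of $\E_s$ is $L+G+H$, where
\[
L(r)=\int_0^{\alpha_1}(e^{-\alpha r^2}-1)\,\alpha^{s/2-1}d\alpha,
\]
and $G$, $H$ are the integrals of $e^{-\alpha r^2}\alpha^{s/2-1}$ over $[\alpha_1,\alpha_2]$ and $[\alpha_2,\infty)$. We omit that factor.

The function $L$ satisfies the hypotheses of Lemma~\ref{lem:mult}. Its eigenvalues $L^\sharp(j)$ are nonnegative for $j\ge1$, because Gaussians are positive definite in $\R^3$. For $k>0$,
\[
\widehat L(k)=\pi\int_0^{\alpha_1}e^{-k^2/4\alpha}\alpha^{s/2-2}d\alpha .
\]
Fix a smooth $0\le\chi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define the Schwartz function $L_1$ by $\widehat{L}_1=(1-\chi)\widehat L$. Applying Lemma~\ref{lem:mult} to $L$ and $L_1$, and collecting in $E_N$ the terms which do not depend on $\omega$, we get
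\[
\E_s(\omega)=E_N+X(G)+X(H)+X(L_1)+\cC'+O(T+\cF/T),
\]
where $\cC'=\sum_{j\ge1}\chi(k_j)L^\sharp(j)\|\mu_j\|_2^2$ satisfies $0\le\cC'\lesssim\cC$. Put $H_1=H\,1_{r\ge1/2}$. Then $X(H)\ge X(H_1)$, with equality if $\omega$ is $\frac12$-separated. So the upper bound follows from Lemma~\ref{lem:CB}, for any fixed $\alpha_1,\alpha_2$.

For the lower bound, take $\phi$ from Lemma~\ref{lem:detect} and $c_0>0$ with $c_0|\phi(\alpha)|\le\alpha^{s/2-1}$. We have $\|L_1\|\to0$ as $\alpha_1\to0$ and $\|H_1\|\to0$ as $\alpha_2\to\infty$. Fix $[\alpha_1,\alpha_2]\supset\operatorname{supp}\phi$ so that $\|L_1\|+\|H_1\|\le c_0/(4C_*)$.

The function $G-c_0G_\phi$ is a positive mixture of Gaussians over a compact range of $\alpha$. It is therefore within $c_0/(4C_*)$, in norm, of a finite positive combination of Gaussians. Now \eqref{eq:gauss} and Lemmas~\ref{lem:CB} and~\ref{lem:detect} give $\E_s(\omega)-E_N\ge\frac12c_0\cF-O(T+\cF/T)$, which suffices for large $T$.
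\end{proof}

\subsection{A configuration with small defect}

\begin{proposition}\label{prop:constr}
For all large $N$ there is a $\frac12$-separated $\omega$ with $\cF+\cC\lesssim T$. If $N$ is even, $\omega$ can be chosen antipodal.
\end{proposition}

\begin{proof}
\emph{Step 1: tiles.} Project a cube radially onto $S$ and subdivide its faces dyadically into tiles of diameter comparable to $\ell=T^{7/10}$. Choose an orthonormal frame at the centre of each face. Pass it by parallel transport from the centre of each dyadic square to the centres of its four children. For a tile $P$, let $\Phi_P$ be the azimuthal equal-area projection about its centre, written in its frame. Near $P$ it has distortion $O(\ell^2/T^2)$.

Let $e$ be the common edge of tiles $P,P'$ in the same face, and let $h$ be the diameter of the smallest dyadic square containing both. Put
\[
d=d_e=\min(T^{1/3},\,2+T^2/h^2).
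\]
The two frames differ by the holonomy of a loop of length $O(h)$, which is $O(h^2/T^2)$. So near $e$ we have $\Phi_{P'}\circ\Phi_P^{-1}=\mathrm{id}+u$ with $|\nabla u|\lesssim1/d$ and $|\nabla^2u|\lesssim1/d^2$. The edges with a given dyadic size of $h$ have total length $O(T^2/h)$. Summing over $\ell\lesssim h\lesssim T$ gives
\begin{equation}\label{eq:budget}
\sum_e\Big(d_e+\frac{\ell}{d_e}\log^3d_e\Big)\lesssim T .
\end{equation}

\emph{Step 2: walls.} Work in the coordinates $\Phi_P$. Replace $e$ by the straight segment with the same ends, and choose axes so that $e\subset\{x_2=0\}$ and $P$ lies above $e$. Mark points $z_0,\dots,z_m$ on $e$ at spacing $d$, with $z_0$ and $z_m$ at distance between $C_0d$ and $2C_0d$ from the ends. For a large constant $C_0$, the rectangles $W_e=[z_0,z_m]\times[0,d]$ are disjoint and lie in their tiles.

Write $\nabla^\perp=(-\partial_2,\partial_1)$. The function
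\[
\Psi(x)=\int_{z_0}^{x_1}u_2(t,0)\,dt-x_2u_1(x_1,0)
\]
has $\nabla^\perp\Psi=u$ on $e$ and $|\nabla^2\Psi|\lesssim1/d$ on $W_e$. Inductively choose affine functions $A_1,\dots,A_m$ with $\nabla^\perp A_i\in\Lambda$ so that $\psi_i=\Psi-A_i$ has these properties:
\begin{itemize}
\item $\psi_1(z_0)=0$ and $\psi_{i+1}(z_i)=\psi_i(z_i)$;
\item on $[z_{i-1},z_i]$ we have $|\nabla\psi_i|\lesssim1$, and $\partial_1\psi_i$ has the sign opposite to $\psi_i(z_{i-1})$.
\end{itemize}
Then $|\psi_i|\lesssim d$ within $O(d)$ of $z_i$. Let $\tau$ be smooth, with $\tau=0$ on $(-\infty,-\frac13]$ and $\tau=1$ on $[\frac13,\infty)$. Let $\zeta$ be smooth, with $\zeta=1$ near $0$ and $\zeta=0$ near $1$. On $W_e$ put
\[
\psi=\zeta\Big(\frac{x_2}d\Big)\Big[\psi_1+\sum_{i=1}^{m-1}\tau\Big(\frac{x_1-z_i}{x_2}\Big)(\psi_{i+1}-\psi_i)\Big].
\]
Each $\psi_{i+1}-\psi_i$ is affine, vanishes at $z_i$ and has bounded gradient. Hence $|\nabla^2\psi(x)|\lesssim1/\min_i|x-z_i|$.

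Define $\Phi=\mathrm{id}+\nabla^\perp\psi$ on each rectangle, and $\Phi=\Phi_P$ on the rest of each tile $P$. Its Jacobian $J$ equals $1$ off the union $W$ of the rectangles, and on $W$
\begin{equation}\label{eq:jac}
|J-1|=|\det\nabla^2\psi|\lesssim1/\min_i|x-z_i|^2.
\end{equation}
Let $\Gamma$ consist of the marked points, the short sides of the rectangles, the unused ends of the edges $e$, and the edges of the cube. Modulo $\Lambda$, the map $\Phi$ is continuous on $S\setminus\Gamma$. Put $\varrho(x)=\dist(x,\Gamma)$. On $B(x,r)$ with $r\le\varrho(x)/2$, in normal coordinates, $\nabla\Phi$ differs from a fixed isometry by
\begin{equation}\label{eq:strain}
O\big(\ell^2/T^2+1_{r\ge\dist(x,W)}/\varrho(x)\big).
\end{equation}

Call \emph{nodes} the marked points, with $d_z=d_e$, together with points at about unit spacing along the rest of $\Gamma$, with $d_z=2$. Joining consecutive nodes along tile edges and short sides gives a connected graph of bounded degree. By \eqref{eq:budget}, $\sum_z\log^3d_z\lesssim T$.

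\emph{Step 3: the points.} Let $\omega'=\{x:\varrho(x)>C_1,\ \Phi(x)\in\Lambda\}$ with $C_1$ large, and let $\mu'$ be its counting measure. Let $Y_0$ be the $\Lambda$-periodic gradient field of mean zero with $\dv Y_0=\sum_{v\in\Lambda}\delta_v-1$. Put
\[
Y=\xi J(\nabla\Phi)^{-1}Y_0\circ\Phi,
\]
where $\xi$ is a $1$-Lipschitz cutoff equal to $0$ for $\varrho\le C_1$ and to $1$ for $\varrho\ge C_1+1$. Without $\xi$, this field has divergence $\mu'-J\,dx$ on $\{\varrho>C_1\}$. So \eqref{eq:jac} gives
\begin{equation}\label{eq:charge}
\mu'-dx=\dv Y+\sum_z\kappa_z,
\end{equation}
where $\kappa_z$ is a measure of total variation $O(\log d_z)$ supported within $O(d_z)$ of the node $z$.

Take a rooted spanning tree of the graph. Starting from the leaves, choose integers $n_z$ so that the sum $F_z$ of $\kappa_{z'}(S)+n_{z'}$ over the subtree of $z$ lies in $[0,1)$. Then $|n_z|\lesssim\log d_z$. At the root $F_z=\#\omega'-N+\sum_{z'} n_{z'}$ is an integer, so it is $0$.

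For each node add $n_z$ points, or remove $-n_z$ points, within distance $r_z=C_2\log d_z$ of $z$. New points are placed at preimages under $\Phi$ of centres of triangles of $\Lambda$, in $\{\varrho>C_1\}$. This is possible for large $C_2$ if we treat the nodes by increasing $d_z$: the disc contains $\gtrsim r_z^2$ sites of each kind, and only $O(r_z)$ have been used.

The resulting set $\omega$ has $N$ points and is $\frac12$-separated. Its irregular points, close pairs and void lie within $O(1)$ of $\Gamma$ or of a changed point. Together with \eqref{eq:strain}, this gives $\cF\lesssim N\ell^4/T^4+\sum_z\log d_z\lesssim T$.

\emph{Step 4: the bound on $\cC$.} By duality it suffices to prove $|\int f\,d\nu|\lesssim\sqrt T$ when $\|\nabla f\|_2\le1$ and $f$ involves only degrees with $k_j\le2$. Such an $f$ also has $\|\nabla^2f\|_2\lesssim1$.

The discs $U_z=B(z,C_2d_z)$ have bounded overlap, and the oscillation of $f$ on $U_z$ is $\lesssim(\log d_z)^{1/2}\|\nabla f\|_{H^1(U_z)}$. Moreover
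\[
\sum_z(\kappa_z(S)+n_z)f(z)=\sum_{z\ne\text{root}}F_z\big(f(z)-f(\text{parent of }z)\big).
\]
So the measures $\kappa_z$ in \eqref{eq:charge} and the changed points contribute $O((\sum_z\log^3d_z)^{1/2})=O(\sqrt T)$ to $\int f\,d\nu$.

It remains to bound $\int Y\cdot\nabla f$. Let $\eta$ be a radial Schwartz function with $\widehat\eta=1$ on $[0,3]$ and $\widehat\eta=0$ on $[4,\infty)$, and let $\eta*Y(x)=\int_S\eta(|x-y|)Y(y)\,dy\in\R^3$. The Cartesian components of $\nabla f$ involve only $k_j\le3$, where $\eta^\sharp(j)\ge\frac12$ by Lemma~\ref{lem:mult}. Hence $|\int Y\cdot\nabla f|\le2\|\eta*Y\|_2$.

In the plane $\eta*Y_0=0$, since the frequencies of $Y_0$ have length at least $2\pi a>4$. Change variables by $\Phi$ on $B(x,\varrho(x)/2)$ and compare with this identity. By \eqref{eq:strain} and the rapid decay of $\eta$,
\[
|\eta*Y(x)|\lesssim\ell^2/T^2+(1+\varrho(x))^{-1}(1+\dist(x,W\cup\Gamma))^{-10}.
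\]
Thus $\|\eta*Y\|_2^2\lesssim N\ell^4/T^4+\sum_z\log d_z\lesssim T$.

Finally, if $N$ is even, perform Steps 1 and 2 on three faces and copy them to the opposite faces by $x\mapsto-x$. Choose the $n_z$ on the quotient graph, whose total charge $(\#\omega'-N)/2$ is an integer, and change points in antipodal pairs. The numbers $F_z$ lift to the edges of the original graph, so the estimates are unchanged.
\end{proof}

\section{The orientation of the crystal}\label{sec:orient}

In this section and the next we assume that
\begin{equation}\label{eq:hyp}
\cF\lesssim MT,\qquad1\le M\le\log N.
\end{equation}
Let $\gamma>0$ be a small absolute constant, and put
\[
w=T^{1/2-\gamma},\qquad\rho=T^{1/2+2\gamma},\qquad R=T^{1/2+3\gamma}.
\]
By averaging, there is a disc of radius $200R$ whose defect is at most
\[
n=CMR^2/T=CMT^{6\gamma}\le T^{7\gamma},
\]
for some constant $C\ge1$. We project it onto the tangent plane at its centre, and write $B_r$ for the planar discs about the origin.

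We use the rigidity theorem of Friesecke, James and M\"uller \cite{FJM}: for a planar disc $B$ and $\Phi\in H^1(B;\R^2)$ there is a rotation $O$ with $\int_B|\nabla\Phi-O|^2\le C\int_B\dist^2(\nabla\Phi,SO(2))$, where $C$ is absolute. By \eqref{eq:chart}, a lattice chart on a disc $B\subset B_{30R}$ thus satisfies
\begin{equation}\label{eq:FJM}
\int_B|\nabla\Phi-O|^2\lesssim\cF(2B)+T^{-1/2}.
\end{equation}

\subsection{A frame field with few singularities}

\begin{lemma}\label{lem:frame}
After a rotation of the plane, there are at most $n$ disjoint discs $H_j$, with radii summing to $O(n^6)$, and a matrix field $A$ on $B_{10R}$ with the following properties. On each $H_j$ we have $A=I$. Off these discs, $A$ is locally the gradient of a lattice chart. Finally, $\int|A-I|^2\lesssim n^{10}$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of irregular points in $B_{100R}$, and $d(x)=\min(R,\dist(x,Z))$. Cover $\{x\in B_{20R}:d(x)\ge n\}$ by discs $B(x_i,d(x_i)/8)$ centred in that set. We need $O(n)$ discs for each dyadic size of $d$, so $O(n^2)$ in all.

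Each doubled disc $D_i$ meets $\omega$, because the void has area at most $n$. So it carries a lattice chart $\Phi_i$, with a rotation $O_i$ as in \eqref{eq:FJM}. If two covering discs meet, then $D_i\cap D_{i'}$ has area $\gtrsim d(x_i)^2$. In that case $O_i$ and $O_{i'}$ agree up to a rotation of $\Lambda$ and an error $O(\sqrt n/d(x_i))$.

Let $y$ maximize $d$ on $\overline{B}_{10R}$, and rotate the plane so that $O_i=I$ for a covering disc containing $y$. Any $x\in B_{10R}$ with $d(x)\ge n^5$ can be joined to $y$ in $B_{20R}$ by a path on which $d\ge d(x)/(10n)$. Indeed, follow the segment and go around the components of the $d(x)/(10n)$-neighbourhood of $Z$, which have diameter at most $d(x)/5$.

Add the errors along a chain of distinct covering discs meeting this path. For a covering disc containing $x$, we can then normalize $\Phi_i$ by a rotation of $\Lambda$ so that $|O_i-I|\lesssim n^4/d(x_i)$. Hence $\int_{D_i}|\nabla\Phi_i-I|^2\lesssim n^8$. When two such covering discs meet, $D_i\cap D_{i'}$ has area $\gtrsim n^{10}$, so the normalized gradients coincide there. This defines $A$ where $d\ge n^5$.

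To obtain the $H_j$, merge the discs of radius $2n^5$ about the points of $Z$ into disjoint discs, without increasing the sum of the radii.
\end{proof}

Write
\[
A-I=\sigma+\begin{pmatrix}0&-\theta\\ \theta&0\end{pmatrix},\qquad\sigma\text{ symmetric}.
\]
Since $|\sigma|\lesssim\dist(A,SO(2))+|A-I|^2$, we can split
\begin{equation}\label{eq:sigma}
\sigma=\sigma'+\sigma'',\qquad\|\sigma'\|_2^2\lesssim n,\qquad\|\sigma''\|_1\lesssim n^{10}.
\end{equation}
With $(\Curl A)_i=\partial_1A_{i2}-\partial_2A_{i1}$, we have the identity
\begin{equation}\label{eq:curl}
\nabla\theta=\Curl\sigma-\Curl A .
\end{equation}
In $B_{9R}$, $\Curl A$ is a measure on the circles $\partial H_j$, of total variation $O(n^6)$. Its mass $b_j$ on $\partial H_j$ is the circulation of $A$ around that circle. Lattice charts with the same gradient differ by a translation in $\Lambda$, so $b_j\in\Lambda$. Let $c_j$ be the centre of $H_j$, and put $b(Q)=\sum_{c_j\in Q}b_j$.

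\subsection{The logarithmic cost of dislocations}

\begin{lemma}\label{lem:flux}
There is a grid of squares $Q$ of side at most $T^{1/3}$ such that
\[
\sum_{Q\cap B_{4R}\ne\emptyset}|b(Q)|\lesssim\frac n{\log T}.
\]
\end{lemma}

\begin{proof}
Consider nested grids in which the squares of generation $k\le L$ have side $100^kT^{1/4}$. Here $L\asymp\log T$ is the last generation with side at most $T^{1/3}$. Call a child square \emph{interior} if it does not touch the boundary of its parent.

Under a uniform random shift of the grids, the squares containing a given point are interior independently, each with probability $0.98^2$. For small $\gamma$, Chernoff's bound and $n\le T^{7\gamma}$ allow us to fix a shift such that every $c_j$ lies in an interior square for at least half of the generations $0,\dots,L-1$. We keep only the squares of generation $L$ meeting $B_{4R}$, and their descendants.

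Let $M_i(Q)$ be the sum of $|b(Q')|$ over the descendants $Q'$ lying $i$ generations below $Q$. It is nondecreasing in $i$. Put
\[
m(Q)=\sum_{i\ge0}2^{-i-1}M_i(Q)\ge|b(Q)|,\qquad m^+(Q)=\sum_{Q'\text{ child of }Q}m(Q').
\]
Then
\begin{equation}\label{eq:mplus}
m^+(Q)-m(Q)=m(Q)-|b(Q)|\ge0.
\end{equation}
Let $m_*$ be the sum of $m(Q)$ over generation $L$. We prove $m_*\lesssim n/L$, and may assume $m_*\ge1$.

Fix a small absolute $\eta>0$. Call $Q$ \emph{simple} if $m(Q)>0$ and $Q$ has an interior child $Q'$ with
\[
m^+(Q)\le(1+\eta)\min\big(m(Q),m(Q')\big).
\]
Let $\mathcal S$ be the set of simple squares of generations $1,\dots,L$. We bound $\sum_{\mathcal S}m(Q)$ from both sides.

\emph{Lower bound.} Choose a random chain $Q_L\supset\dots\supset Q_0$. The square $Q_L$ has probability $m(Q_L)/m_*$, and each child $Q_{k-1}$ has conditional probability $m(Q_{k-1})/m^+(Q_k)$. By \eqref{eq:mplus}, the chain passes through a given $Q$ with probability at most $m(Q)/m_*$. Consider the sums of nonnegative terms
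\[
X_1=\sum_{k=1}^L\log\frac{m^+(Q_k)}{m(Q_k)},\qquad X_2=\sum_{k=1}^L\log\frac{m^+(Q_k)}{m(Q_{k-1})}.
\]
A chain has probability $e^{-X_1}m(Q_0)/m_*$. So $\mathbb E\,e^{X_1}\le\sum|b_j|\lesssim n^6$, and $\mathbb EX_1\lesssim\log n$. Next, $\mathbb EX_2$ is the entropy of $Q_0$ given $Q_L$. It is at most $\log n$, because $Q_0$ contains some $c_j$.

Hence the expected number of $k$ for which a term of $X_1$ or $X_2$ exceeds $\log(1+\eta)$ is $O(\eta^{-1}\log n)$. This is at most $L/4$ if $\gamma$ is small. At least $L/2$ steps of every chain go to an interior child, so on average the chain contains at least $L/4$ simple squares. Therefore
\begin{equation}\label{eq:many}
\sum_{Q\in\mathcal S}m(Q)\ge Lm_*/4 .
\end{equation}

\emph{Upper bound.} Let $Q\in\mathcal S$ have side $t$. By \eqref{eq:mplus}, $|b(Q)|\ge(1-\eta)m(Q)>0$. Since $b(Q)\in\Lambda$, it follows that $m(Q)\ge1$. The children $Q''\ne Q'$ satisfy $\sum m(Q'')\le2\eta\,m(Q)$.

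By cutting off an affine function, choose $\psi_Q$ supported in $Q$ with $|\nabla^i\psi_Q|\lesssim t^{1-i}$ for $i\le3$, such that $\varphi=\nabla^\perp\psi_Q$ equals $b(Q)/|b(Q)|$ on $Q'$. Write $\varphi(c_j)$ as a telescoping sum over the centres of the nested squares containing $c_j$. This gives
\[
\Big|\sum_{c_j\in Q''}b_j\cdot\varphi(c_j)\Big|\lesssim\sum_{i\ge0}100^{-i}M_i(Q'')\lesssim m(Q'').
\]
Thus $\sum_jb_j\cdot\varphi(c_j)\ge m(Q)/2$ for small $\eta$.

Now test \eqref{eq:curl} against $\varphi$, which has no divergence. Moving $\Curl A$ to the centres $c_j$ and discarding $\sigma''$ costs $O(n^{12}/t)=o(1)$. Hence
\[
1\le m(Q)\lesssim\Big|\int\sigma':\operatorname{cof}\nabla^2\psi_Q\Big|,
\]
and so $m(Q)$ is also bounded by a constant times the square of the right side.

The functions $\nabla^2\psi_Q$ have mean zero. The inner product of two of them is $0$ for disjoint squares, and $O((t'/t)^2)$ for nested squares of sides $t'\le t$. By Schur's test with weights $t$, they satisfy Bessel's inequality up to a constant. Consequently
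\[
\sum_{Q\in\mathcal S}m(Q)\lesssim\|\sigma'\|_2^2\lesssim n.
\]
Together with \eqref{eq:many}, this proves the lemma.
\end{proof}

\subsection{The normals to the rows}
Choose axes so that $\Lambda$ has a shortest vector along $e_2$, and put $q=2\pi a$. Then $e^{iqv_1}=1$ for all $v\in\Lambda$. The unit normal to the corresponding rows of $\omega$ is
\[
\bn(x)=A(x)^{\mathsf T}e_1/|A(x)^{\mathsf T}e_1|.
\]
Let $\bN(x)$ be the unit tangent vector to $S$ at $x$ whose projection points along $\bn(x)$. Fix a smooth $\chi\ge0$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Define on $S$ the \emph{wave packet}
\begin{equation}\label{eq:packet}
\varphi_x(y)=\chi(|y-x|/w)\,e^{iq\,\bN(x)\cdot(y-x)} .
\end{equation}

\begin{proposition}\label{prop:orient}
Let $\lambda=M/\log T$. For $\rho\le|h|\le R$,
\begin{equation}\label{eq:modulus}
\frac1{R^2}\int_{B_R}|\bn(x+h)-\bn(x)|\,dx\lesssim\frac{\lambda|h|}T .
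\end{equation}
Moreover, there is $\mathcal G\subset B_R$ with $|B_R\setminus\mathcal G|=o(R^2)$ such that every $x\in\mathcal G$ satisfies $|\bn(x)-e_1|\le T^{-1/4}$ and $|\int\varphi_x\,d\nu|\gtrsim w^2$.
\end{proposition}

\begin{proof}
In \eqref{eq:curl}, move the part of $\Curl A$ on $\partial H_j$ to the centre $x_Q$ of the square of Lemma~\ref{lem:flux} containing $c_j$. In $B_{3R}$ we get
\[
\nabla\theta=-\sum_Qb(Q)\delta_{x_Q}+\dv\mathfrak m,
\]
where $\mathfrak m$ is a matrix of measures. By \eqref{eq:sigma}, its total variation is $O(\|\sigma\|_1+n^6T^{1/3})=O(R\sqrt n)$.

Let $\theta_t$ be the mollification of $\theta$ at scale $t\le R/4$. In $L^1(B_{2R})$, both $t\nabla\theta_t$ and $\theta_t-\theta_{2t}$ have norm $O(tn/\log T+R\sqrt n)$. Also $\|\theta-\theta_{1/T}\|_1\lesssim R^2/T$, because $\theta$ is bounded, piecewise constant, and has jumps on a set of length $O(R^2)$. Summing over dyadic $t$ between $1/T$ and $|h|/4$ gives
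\[
\|\theta(\cdot+h)-\theta\|_{L^1(B_R)}\lesssim\frac{|h|n}{\log T}+R\sqrt n\log T\lesssim\frac{|h|n}{\log T},
\]
since $\rho\sqrt n\ge RT^{2\gamma}$. The same bound holds for $\sigma$, hence for $A$ and for $\bn$. This is \eqref{eq:modulus}.

Next cover $B_R$ by discs $B$ of radius $w$ with bounded overlap. The average of $\cF(10B)$ is $O(MT^{-2\gamma})$. So all but a proportion $o(1)$ of these discs have $\cF(10B)\le T^{-\gamma}$, with $10B$ disjoint from the $H_j$. For such a disc, $A=\nabla\Phi$ on $3B$, and $\int_{3B}|A-O|^2\lesssim T^{-\gamma}$ by \eqref{eq:FJM}.

For all but a proportion $o(1)$ of the points $x\in B$ we then have $|A(x)-O|\le T^{-\gamma/4}/w$. For these $x$, the first component $\Phi_1$ of $\Phi$ satisfies $\int_{3B}|\nabla\Phi_1-\bn(x)|^2=o(1)$. By Poincar\'e's inequality, $\Phi_1(y)-\bn(x)\cdot y$ is constant on $3B$ up to $o(1)$ in mean square. It is affine on each triangle, so the same holds on the points of $\omega$ in the support of $\varphi_x$. At those points $e^{iq\Phi_1}=1$. Hence $|\sum_{y\in\omega}\varphi_x(y)|\gtrsim w^2$, while $\int\varphi_x\,dy=o(w^2)$.

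Finally, by Lemma~\ref{lem:frame}, $|\bn-e_1|>T^{-1/4}$ only on a set of area $O(n^{10}T^{1/2})=o(R^2)$.
\end{proof}

\section{Focusing and the discrepancy}\label{sec:focus}

\subsection{Many normal geodesics meet}
The geodesic leaving $x$ in the direction $\bN(x)$ arrives, after an angle $t$, at
\[
F_t(x)=x\cos t+T\,\bN(x)\sin t .
\]

\begin{theorem}\label{thm:geom}
Every configuration satisfying \eqref{eq:hyp} has
\[
\sup_{C\text{ cap}}|\nu(C)|\gtrsim M^{-1/2}\sqrt T\log T.
\]
\end{theorem}

\begin{proof}
Let $H=\{h\in\R^2:|h_1|\le\rho,\ \rho\log T\le h_2\le R/4\}$, so that $\int_Hdh/h_2\asymp\rho\log T$. Fix $h\in H$. By Proposition~\ref{prop:orient} and Markov's inequality, at least half of the points $x\in B_{R/2}$ satisfy
\begin{equation}\label{eq:pair}
x,\,x+h\in\mathcal G,\qquad T|\bn(x+h)-\bn(x)|\le C_3\lambda h_2,
\end{equation}
where $C_3\ge1$ is a large constant. By Fubini's theorem we can fix $x$ so that the set $H_x$ of those $h\in H$ satisfying \eqref{eq:pair} has $\int_{H_x}dh/h_2\gtrsim\rho\log T$.

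The point of $S$ above $y\in B_R$ is $(y,T)+O(R^2/T)$, and $T\bN(y)=(T\bn(y),-\bn(y)\cdot y)+O(R^2/T)$. Let $h\in H_x$ and $\beta=T(\bn(x+h)-\bn(x))$. Then $|\beta|\lesssim R$. Both unit vectors are within $T^{-1/4}$ of $e_1$, so $|\beta_1|\lesssim RT^{-1/4}$. Therefore
\[
F_t(x+h)-F_t(x)=\big(h_1\cos t,\ h_2\cos t+\beta_2\sin t,\ -h_1\sin t\big)+O(RT^{-1/4}).
\]
This is $O(\rho)$ whenever
\begin{equation}\label{eq:hit}
|\cot t+\beta_2/h_2|\le\rho/h_2 .
\end{equation}

Choose $\cot t$ uniformly at random in $[-2C_3\lambda,2C_3\lambda]$. Since $\lambda\lesssim1$, the angle $t$ stays in a fixed compact subset of $(0,\pi)$. Since $|\beta_2/h_2|\le C_3\lambda$ and $\rho/h_2\le\lambda$, condition \eqref{eq:hit} holds with probability $\rho/(2C_3\lambda h_2)$. So for some $t$ the set of $h\in H_x$ satisfying \eqref{eq:hit} has area $\gtrsim\rho^2\lambda^{-1}\log T$.

Take a maximal $3w$-separated subset of that set, with $m$ elements. Then $mw^2\gtrsim\rho^2\lambda^{-1}\log T$, and Lemma~\ref{lem:wave} applies to the packets $\varphi_{x+h}$. It gives
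\[
\sup_C|\nu(C)|^2\gtrsim\frac{T\log T}\lambda=\frac{T\log^2T}M.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Dilate $\omega_N$ to $S$. This multiplies energy differences by $T^{-s}$, so $\omega$ is within $O(MT)$ of the minimal energy on $S$. By Propositions~\ref{prop:energy} and~\ref{prop:constr}, that minimum is $E_N+O(T)$. The lower bound in Proposition~\ref{prop:energy} then gives \eqref{eq:hyp}. Since $D(\omega_N)=N^{-1}\sup_C|\nu(C)|$ and $T\asymp\sqrt N$, Theorem~\ref{thm:geom} finishes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:proj}}
By Proposition~\ref{prop:energy}, the antipodal set of Proposition~\ref{prop:constr} has energy within $O(\sqrt N)$ of the minimum. This is the first assertion. A minimizer on $\RP$ lifts to a minimizer among antipodal sets, so Theorem~\ref{thm:main} applies to the lift with $M=O(1)$.

A cap smaller than a hemisphere projects bijectively onto a ball of $\RP$, which contains the same number of points. Larger caps are handled by taking complements and limits. So the ball discrepancy of the minimizer is at least the cap discrepancy of its lift.\qed

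\section{Auxiliary lemmas}\label{sec:aux}

We identify radial functions on $\R^2$ with their profiles. The kernel $K(|x-y|)$ acts on the spherical harmonics of degree $j$ on $S$ by the scalar
\[
K^\sharp(j)=2\pi\int_0^{2T}K(r)\,P_j\Big(1-\frac{r^2}{2T^2}\Big)\,r\,dr,
\]
where $P_j$ is the Legendre polynomial. Thus $\sum_{x,y\in\omega}K(|x-y|)=\sum_jK^\sharp(j)\|\mu_j\|_2^2$.

\begin{lemma}\label{lem:mult}
We have $\sum_j(1+k_j)^{-4}\|\mu_j\|_2^2\lesssim N+\cF$.

Let $K$ be smooth and radial on $\R^2$, with $\Delta K\in L^1$ and $|\nabla^iK|\lesssim_i(1+r)^{-i}$ for $i\ge1$. Then $|K^\sharp(j)|\lesssim k_j^{-2}$ for $j\ge1$, and
\[
|K^\sharp(j)-\widehat K(k_j)|\lesssim T^{-1}(1+k_j)^{-4}\qquad\text{for }k_j\ge1.
\]
If $K$ is a Schwartz function, the last bound holds for all $j\ge0$.
\end{lemma}

\begin{proof}
Sobolev's inequality on unit discs and \eqref{eq:cells} give $|\int f\,d\mu|\lesssim(N+\cF)^{1/2}\|f\|_{H^2}$. The first claim is the dual statement.

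By Hilb's formula \cite[Thm.~8.21.6]{Sz}, $P_j(\cos t)=J_0((j+\frac12)t)+O(t^2)$ uniformly in $j$. With $r=2T\sin(t/2)$, this differs from $J_0(k_jr)$ by $O(\min(1,(1+\sqrt{k_jr})r^2/T^2))$. So every radial $g$ with $|g|\lesssim(1+r)^{-4}$ satisfies
\begin{equation}\label{eq:hilb}
|g^\sharp(j)-\widehat g(k_j)|\lesssim(1+k_j)T^{-3/2}.
\end{equation}
This settles the Schwartz case for $k_j\le1$.

On functions of the chordal distance, the Laplacian of $S$ is
\[
\Delta_S=\Delta-(4T^2)^{-1}(r^2\partial_r^2+3r\partial_r),
\]
and its eigenvalues are $-k_j^2+1/(4T^2)$. By hypothesis, $\Delta_S^iK$ is bounded in $L^1(S)$ for each $i\ge1$. Hence $K^\sharp(j)=O(k_j^{-2i})$ for $j\ge1$, and the same holds for $\widehat K(k_j)$.

Moreover $\|\Delta_S^2K-\Delta^2K\|_{L^1(S)}\lesssim T^{-2}\log T$. Applying \eqref{eq:hilb} to $g=\Delta^2K$ gives $|K^\sharp(j)-\widehat K(k_j)|\lesssim T^{-3/2}$ for $k_j\ge1$. Interpolating with the rapid decay finishes the proof.
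\end{proof}

\begin{lemma}\label{lem:wave}
Assume \eqref{eq:hyp}, and let $t$ lie in a fixed compact subset of $(0,\pi)$. Let $\varphi_{x_1},\dots,\varphi_{x_m}$ be packets \eqref{eq:packet} with disjoint supports and $|\int\varphi_{x_i}d\nu|\gtrsim w^2$. If all the points $F_t(x_i)$ lie in a disc of radius $O(\rho)$, then
\[
mw^2\lesssim\rho^2T^{-1}\sup_{C\text{ cap}}|\nu(C)|^2 .
\]
\end{lemma}

\begin{proof}
Choose unimodular constants $c_i$ so that $f=\sum c_i\varphi_{x_i}$ has $\int f\,d\nu\gtrsim mw^2$. Note that $\|f\|_2^2\asymp mw^2$. Let $P$ act on harmonics of degree $j$ by $k_j$. Let $g\in C_c^\infty(0,\infty)$ equal $1$ near $q$, and put $u=e^{-itTP}g(P)f$.

Rescale to the unit sphere and take $1/T$ as semiclassical parameter. A packet has width $T^{-1/2-\gamma}$ in position and $T^{-1/2+\gamma}$ in momentum. So, up to $O(T^{-\infty})$, it is microlocalized in the ball of radius $\rho/T=T^{-\delta}$ about $(x_i/T,q\bN(x_i))$, where $\delta=\frac12-2\gamma<\frac12$. The functional calculus and Egorov's theorem hold for the symbol classes $S_\delta$ with $\delta<\frac12$; see \cite{Zw} and \cite[\S3]{DG}. They give $g(P)^2f=f+O(T^{-\infty})$, and $u=O(T^{-\infty})$ outside a disc of radius $O(\rho)$ containing the points $F_t(x_i)$. By Cauchy--Schwarz,
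\begin{equation}\label{eq:L1}
\|u\|_1\lesssim\rho\|f\|_2 .
\end{equation}

Let $\mathsf C_\tau$ be the operator which integrates a function over the caps of angular radius $\tau$. Suppose $\tau$ lies in a compact subset of $(0,\pi)$ and $k_j\in\operatorname{supp}g$. By Darboux's asymptotic formula \cite[Thm.~8.21.8]{Sz}, the eigenvalue of $\mathsf C_\tau$ in degree $j$ is
\[
2\pi T^2\int_0^\tau P_j(\cos v)\sin v\,dv=\frac{(8\pi T\sin\tau)^{1/2}}{k_j^{3/2}}\Big(\sin\big(k_jT\tau-\tfrac\pi4\big)+O(T^{-1})\Big).
\]
Let $\phi$ be the Schwartz function on $\R$ for which $\int\phi(v)e^{ikv}dv$ equals $k^{3/2}g(k)$ when $k>0$ and vanishes when $k\le0$. For a suitable absolute constant $c\in\mathbb C$, the operator
\[
\mathsf T=cT^{-1/2}\int_{|v|\le\sqrt T}\frac{\phi(v)}{\sqrt{\sin(t+v/T)}}\,\mathsf C_{t+v/T}\,dv
\]
has eigenvalues $g(k_j)e^{itTk_j}+O(1/T)$ for $k_j\in\operatorname{supp}g$. Hence
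\[
f=\mathsf Tu+f'+O(T^{-\infty}),
\]
where $f'$ has spectrum in $\operatorname{supp}g$ and $\|f'\|_2\lesssim\|f\|_2/T$.

The first claim of Lemma~\ref{lem:mult} gives $|\int f'd\nu|\lesssim\|f\|_2$. By Fubini's theorem, $|\int\mathsf C_\tau u\,d\nu|\le\|u\|_1\sup_C|\nu(C)|$. Using \eqref{eq:L1} we conclude that
\[
mw^2\lesssim\Big(\rho T^{-1/2}\sup_C|\nu(C)|+1\Big)\sqrt m\,w .
\]
Since $w\to\infty$, the lemma follows.
\end{proof}

\end{document}
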